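\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Def}[The]{Definition}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\BV}{{\rm BV}}
\newcommand{\SBV}{{\rm SBV}}
\newcommand{\dv}{{\rm div}}
\newcommand{\res}{\llcorner}

\begin{document}

\title[Characteristics and SBV Regularity in Several Dimensions]{A Characteristic Formula and the SBV Problem\\
for Multidimensional Scalar Conservation Laws\\
with General Flux Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

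\begin{abstract}
We determine how much of the one-dimensional theory of characteristics and of SBV regularity remains true for $u_t+\dv_xf(u)=0$ in $\R^d$, for data of locally bounded variation and without any convexity of the flux. There are three main results.
\begin{itemize}
\item[(i)] An entropy solution is constant along the backward characteristic of almost every point, until this line reaches the initial plane or its focal point. In particular, the classical formula $u=\varphi(x-tf'(u))$ holds almost everywhere on the set where $t\,f''(u)\cdot\nabla u<1$.
\item[(ii)] The measure $\dv_xf'(u)$ has no Cantor part. This holds in every dimension, for every $C^2$ flux, and for every bounded weak solution in BV, admissible or not.
\item[(iii)] The SBV regularity theorem of Ambrosio and De Lellis fails for every $C^3$ flux in every dimension $d\ge2$: there is an entropy solution, with small continuous BV data, whose derivative has a Cantor part at all times.
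\end{itemize}
The second result extends to balance laws and to Hamilton--Jacobi equations with nonconvex Hamiltonians. For instance, every Lipschitz solution of the eikonal equation whose gradient is in BV has its gradient in SBV.
\end{abstract}

\keywords{Multidimensional conservation laws, entropy solutions, characteristics, SBV regularity, Cantor part, nonconvex flux, Hamilton--Jacobi equations.}

\maketitle
\tableofcontents

\section{Introduction}

This paper studies the fine structure of solutions of the Cauchy problem
\begin{align}
&u_t+\dv_xf(u)=0\qquad\text{for }(t,x)\in(0,\infty)\times\R^d,\label{1.1}\\
&u|_{t=0}=\varphi(x),\label{1.2}
\end{align}
where $\varphi\in L^\infty(\R^d)\cap\BV_\loc(\R^d)$ and $f\in C^2(\R;\R^d)$ is arbitrary. A smooth solution is constant along straight lines and satisfies
\begin{equation}\label{1.3}
u(t,x)=\varphi\big(x-tf'(u(t,x))\big).
\end{equation}
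Two questions arise once shocks have formed. What remains of \eqref{1.3}? And is the derivative of the solution made only of shocks and an integrable density, or can it contain a Cantor part?

For $d=1$ both questions are well understood. For convex fluxes the first is answered by the Lax--Oleinik formula and by the generalized characteristics of Dafermos \cite{D77}. Cao--Chen--Yang \cite{CCY} obtained a formula for degenerate convex fluxes by integrating the defect in \eqref{1.3}, deduced from it the global pattern of characteristics and shocks, and proposed \eqref{1.3} as a guide for more general equations. Characteristics for nonconvex fluxes were described by Dafermos \cite{D85} and Bianchini--Marconi \cite{BM}.

On the second question, Ambrosio--De Lellis \cite{ADL} proved that, if $f''>0$, entropy solutions are special functions of bounded variation (SBV). Their theorem was extended to nonconvex fluxes by Robyr \cite{R} and Marconi \cite{M}, and to one-dimensional systems by Bianchini--Caravenna \cite{BC} and Bianchini--Yu \cite{BY}. Bianchini--De Lellis--Robyr \cite{BDR} and Bianchini--Tonon \cite{BT1,BT2} treated Hamilton--Jacobi equations with convex Hamiltonians. These works rely on the ordering of characteristics on the line, on wave-front tracking, or on the minimizers of a convex variational problem.

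None of these tools is available for \eqref{1.1} when $d\ge2$. The solution is in $\BV_\loc$ by the work of Vol'pert \cite{V} and Kru\v{z}kov \cite{K}. For genuinely nonlinear fluxes and bounded data, De Lellis--Otto--Westdickenberg \cite{DOW} proved that the jump set is rectifiable, and Silvestre \cite{S} proved continuity off that set and constancy along characteristics for continuous solutions. The kinetic formulation \cite{LPT} also gives a Lagrangian representation of the subgraph \cite{BBM}. However, shocks may be dense, and these results neither produce a characteristic segment through a typical point nor say anything about the Cantor part. Ambrosio--De Lellis--Mal\'y \cite{ADM} related SBV regularity to a question about the divergence of general BV vector fields, but Bianchini--Gusev \cite{BG} answered that question in the negative.

We answer the two questions in all dimensions.
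\begin{enumerate}
\item[(i)] \emph{Characteristics.} The backward characteristic of almost every point carries a constant value until it reaches $t=0$ or an explicit focal time, whatever the shock set is (Theorem \ref{T1}).
\item[(ii)] \emph{The part of SBV regularity that survives.} The divergence of the characteristic velocity has no Cantor part. No entropy condition is needed (Theorem \ref{T2}).
\item[(iii)] \emph{The part that fails.} For $d\ge2$, no flux removes the Cantor part of the full derivative (Theorem \ref{T3}).
\end{enumerate}

The results are stated in \S2. In \S3 we prove a general theorem for systems with a single characteristic field, from which (i) and (ii) follow in \S4. The counterexample is built in \S5, and \S6 treats other equations. The facts on BV functions that we use are listed in Appendix A.

\section{Main Theorems and Their Consequences}

For $u\in\BV_\loc(\Omega;\R^m)$ with $\Omega\subset\R^n$ open, we write as in \cite{AFP}
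$$
Du=\nabla u\,\cL^n+D^cu+(u^+-u^-)\otimes\nu\,\cH^{n-1}\res J_u,\qquad D^du:=\nabla u\,\cL^n+D^cu .
$$
Here $D^cu$ is the Cantor part, $J_u$ is the jump set, and $\nu$ points to the side of the trace $u^+$. The approximate limit $\tilde u$ is defined outside the approximate discontinuity set $S_u$. The class $\SB V_\loc$ is defined by $D^cu=0$. The Cantor and diffuse parts of the spatial divergence of a field are denoted by $\dv_x^c$ and $\dv_x^d$.

\begin{Def}
A \emph{weak solution} in an open set $\Omega\subset\R^{1+d}$ is a bounded function satisfying \eqref{1.1} in distributions. It is an \emph{entropy solution} if, for every $k\in\R$,
$$
|u-k|_t+\dv_x\big({\rm sgn}(u-k)(f(u)-f(k))\big)\le0 .
$$
\end{Def}

By \cite{K}, problem \eqref{1.1}--\eqref{1.2} has a unique entropy solution in $C([0,\infty);L^1_\loc)$. It obeys the comparison principle, it belongs to $\BV_\loc([0,\infty)\times\R^d)$, and $u(t,\cdot)\in\BV_\loc(\R^d)$ for every $t$.

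\subsection{The characteristic formula}

\begin{The}[Characteristic formula]\label{T1}
Let $f\in C^2(\R;\R^d)$ and $\varphi\in L^\infty\cap\BV_\loc$, and let $u$ be the entropy solution of \eqref{1.1}--\eqref{1.2}. Set
$$
q:=f''(u)\cdot\nabla_xu,\qquad
t_*(t,x):=\begin{cases}t-1/q(t,x)&\text{if }tq(t,x)>1,\\ 0&\text{otherwise}.\end{cases}
$$
Then, for almost every $(t,x)$, the following statements hold.
\begin{itemize}
\item[(i)] For every $s\in(t_*,t]$,
\begin{equation}\label{2.1}
\tilde u\big(s,\,x+(s-t)f'(u(t,x))\big)=u(t,x).
\end{equation}
\item[(ii)] If $tq(t,x)<1$, then \eqref{1.3} holds at $(t,x)$.
\item[(iii)] Identity \eqref{2.1} persists for $s>t$, for a positive time, and at least until the line meets $J_u$ or $1+(s-t)q(t,x)$ vanishes.
\end{itemize}
\end{The}

\begin{Rem}
The case $tq>1$ does occur. Already for $d=1$ and a nonconvex flux, a curved contact discontinuity emits characteristics tangentially, and $t-1/q$ is then the time of emission. Theorem \ref{T1} says that in every dimension almost every characteristic is born either on the initial plane or at a focal point.
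\end{Rem}

\subsection{The Cantor part}

\begin{The}[Absence of a Cantor part in the divergence]\label{T2}
Let $f\in C^2(\R;\R^d)$, and let $u\in\BV_\loc(\Omega)$ be any weak solution of \eqref{1.1} in an open set $\Omega\subset\R^{1+d}$. Then
\begin{equation}\label{2.2}
\dv_x^cf'(u)=f''(\tilde u)\cdot D^c_xu=0\qquad\text{in }\Omega .
\end{equation}
Moreover, $\dv_xf'(u(t,\cdot))$ has no Cantor part for almost every $t$.
\end{The}

\begin{The}[Persistence of a Cantor part]\label{T3}
Let $d\ge2$ and $f\in C^3(\R;\R^d)$. Every open interval contains a value $v_0$ with the following property. For each $\varepsilon>0$ there is a continuous function $\varphi$ with
$$
\|\varphi-v_0\|_{L^\infty(\R^d)}+\|\varphi-v_0\|_{\BV(\R^d)}<\varepsilon
$$
such that the entropy solution of \eqref{1.1}--\eqref{1.2} satisfies $D^cu(t,\cdot)\ne0$ for every $t\ge0$.
\end{The}

\begin{Cor}[Fluxes with SBV regularization]\label{C1}
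Let $f\in C^3(\R;\R^d)$. The entropy solution belongs to ${\rm SBV}_\loc((0,\infty)\times\R^d)$ for every $\varphi\in L^\infty\cap\BV_\loc$ if and only if
$$
d=1\qquad\text{and}\qquad\cL^1\{v:\,f''(v)=0\}=0 .
$$
\end{Cor}

\begin{Rem}
Theorem \ref{T3} covers the two-dimensional Burgers flux $f=(u^2/2,u^3/3)$. There $f''$ and $f'''$ are linearly independent, so that \eqref{2.2} and $D^c_xu\neq0$ force $f'''(\tilde u)\cdot D_x^cu\ne0$. Hence \eqref{2.2} cannot be iterated to higher derivatives of the flux.
\end{Rem}

\medskip\noindent
\textbf{Comparison with earlier results.}
To our knowledge, Theorems \ref{T1}--\ref{T3} are new for $d\ge2$. For $d=1$ and entropy solutions, results of the type of Theorems \ref{T1} and \ref{T2} are contained in \cite{ADL,BM,BY,M,R}, and what Theorem \ref{T2} adds is that admissibility is not needed. In two respects the one-dimensional theory goes further. It allows data that are merely bounded, under nonlinearity assumptions on $f$, and it gives a countable set of exceptional times, whereas ours is a null set. We also note that the Cantor part in Theorem \ref{T3} is present in the datum. We do not decide whether it can be created from SBV data.

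\section{Characteristics of BV Solutions with a Single Characteristic Field}

Write $z=(t,x)$. Let $V:\R^{1+d}\times\R^m\to\R^d$ and $G:\R^{1+d}\times\R^m\to\R^m$ be $C^1$ with bounded first derivatives, and put $A:=(1,V)$. A \emph{characteristic} is a solution of
\begin{equation}\label{3.1}
\dot x=V(s,x,p),\qquad\dot p=G(s,x,p).
\end{equation}
Let $\Omega\subset\R^{1+d}$ be open, and let $u\in L^\infty(\Omega;\R^m)\cap\BV_\loc(\Omega;\R^m)$ satisfy
\begin{align}
&D^du\;A(z,\tilde u)=G(z,u)\,\cL^{1+d},\label{H1}\\
&A(z,u^\pm)\cdot\nu\ \text{ are integrable with respect to $\cH^d\res J_u$ on compact subsets of $\Omega$.}\label{H2}
\end{align}
Condition \eqref{H1} says that the equation holds away from the jumps. Condition \eqref{H2} is a weak substitute for the Rankine--Hugoniot relation.

Let $z=(t,x)$ be a point of approximate differentiability of $u$, and let $(x_z(s),p_z(s))$ be the characteristic through $(z,\tilde u(z))$. Consider the characteristics issued at time $t$ from the points $(y,\tilde u(z)+\nabla_xu(z)(y-x))$. We denote by $\Delta_z(s)$ the Jacobian determinant, at $y=x$, of their position at time $s$.

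\begin{The}\label{TG}
Assume \eqref{H1}--\eqref{H2}.
\begin{itemize}
\item[(i)] $\dv_x^c\,V(\cdot,u)=0$ in $\Omega$.
\item[(ii)] For almost every $z=(t,x)\in\Omega$ there is a largest open interval $(t_-,t_+)\ni t$ on which
$$
(s,x_z(s))\in\Omega\setminus S_u,\qquad\tilde u(s,x_z(s))=p_z(s),\qquad\Delta_z(s)\ne0 .
$$
At each finite endpoint $s$, either $(s,x_z(s))\notin\Omega$, or $\Delta_z(s)=0$, or $(s,x_z(s))\in J_u$.
\item[(iii)] Assume in addition that
\begin{equation}\label{Lax}
A(z,u^+)\cdot\nu\le0\le A(z,u^-)\cdot\nu\qquad\cH^d\text{-a.e. on }J_u .
\end{equation}
Then, for almost every $z$ with $t_->-\infty$, one of the first two alternatives holds at $t_-$.
\end{itemize}
\end{The}

The proof has three ingredients. We lift Lebesgue measure to the graph of $u$, in the spirit of the kinetic formulation \cite{LPT}. We show that the lifted measure is carried by countably many smooth families of characteristics. Finally, a Gronwall argument shows that a characteristic can enter or leave the graph only through a jump.

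\subsection{Transport of the graph measure}

Let $\mu$ be the image of $\cL^{1+d}\res\Omega$ under $z\mapsto(z,\tilde u(z))$, and let $X:=A\cdot\nabla_z+G\cdot\nabla_p$. By \eqref{H2}, the formula
\begin{equation}\label{3.2}
\int\psi\dd\lambda:=\int_\Omega\psi(z,\tilde u)\dd\big(\dv_x^dV(\cdot,u)\big)
+\int_{J_u}\big(\psi(z,u^+)A(z,u^+)-\psi(z,u^-)A(z,u^-)\big)\cdot\nu\dd\cH^d
\end{equation}
defines a signed Radon measure $\lambda$ on $\Omega\times\R^m$. We call a subset of $\R^{1+d}\times\R^m$ \emph{invariant} if it is a union of complete characteristics.

\begin{Lem}\label{L1}
For every invariant Borel set $\Gamma$ and every $\psi\in C^1_c(\Omega\times\R^m)$,
\begin{equation}\label{3.3}
-\int_\Gamma X\psi\dd\mu=\int_\Gamma\psi\dd\lambda .
\end{equation}
\end{Lem}

\begin{proof}
The field $\psi(z,u)A(z,u)$ is in BV and has compact support, so that its space-time divergence has total mass zero. By the chain rule and \eqref{H1}, the diffuse part of this divergence is
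$$
(X\psi)(z,u)\,\cL^{1+d}+\psi(z,\tilde u)\,\dv^d_xV(\cdot,u).
$$
Its jump part gives the last term in \eqref{3.2}. This proves \eqref{3.3} when $\Gamma$ is the whole space.

Label each characteristic by its value $\zeta\in\R^{d+m}$ at time $0$. The change of variables $(t,x,p)\mapsto(t,\zeta)$ is a $C^1$ diffeomorphism which turns $X$ into $\partial_t$. Replacing $\psi$ by $\gamma(\zeta)\psi$, we obtain
$$
-\int\gamma\,X\psi\dd\mu=\int\gamma\,\psi\dd\lambda
$$
for every $\gamma\in C^1$. By the monotone class theorem, this extends to all bounded Borel functions $\gamma$, and in particular to indicator functions.
\end{proof}

Given $\tau\in\R$ and $\beta\in C^1(\R^d;\R^m)$, let $(x(s,y),p(s,y))$ be the characteristic with value $(y,\beta(y))$ at time $\tau$. The associated \emph{sheet} is the closed invariant set
$$
\Gamma=\big\{(s,x(s,y),p(s,y)):\,(s,y)\in\R^{1+d}\big\},
$$
which is parametrized injectively by $(s,y)$. We set
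\begin{gather*}
\Phi(s,y):=(s,x(s,y)),\qquad\Delta(s,y):=\det\nabla_yx(s,y),\qquad O:=\Phi^{-1}(\Omega),\\
F:=\big\{(s,y)\in O:\ \Phi(s,y)\notin S_u,\ \ \tilde u(\Phi(s,y))=p(s,y)\big\}.
\end{gather*}
The map $\Phi$ is $C^1$ with Jacobian $\Delta$, and $\Delta$ is $C^1$ in $s$. Distinct characteristics do not meet in $(z,p)$-space, so $\Phi$ is injective on $F$. By the area formula, $\mu\res\Gamma$ is the measure $\alpha\dd s\dd y$ in the parameters $(s,y)$, where
\begin{equation}\label{3.4}
\alpha:=|\Delta|\,\mathbf 1_F .
\end{equation}
Every function in $C^1_c(O)$ is the restriction to $\Gamma$ of a function in $C^1_c(\Omega\times\R^m)$. Thus Lemma \ref{L1} gives, in the same parameters,
\begin{equation}\label{3.5}
D_s\alpha=\lambda\res\Gamma\qquad\text{in }O .
\end{equation}

\begin{Lem}\label{L2}
There are countably many sheets whose union carries both $\mu$ and $\lambda$.
\end{Lem}

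\begin{proof}
Fix $0\le\chi\in C^1_c(\Omega)$. In the variables $(t,\zeta)$ write $\chi\mu=\dd t\otimes\mu_t$, where $\mu_t$ is the image of $\chi(t,\cdot)\cL^d$ under $x\mapsto\zeta(t,x,u(t,x))$. By Lemma \ref{L1}, the distribution $\lambda':=\partial_t(\chi\mu)=\chi\lambda+(X\chi)\mu$ is a finite measure. Testing with a countable dense family of functions of $\zeta$, we find a set $\mathcal T\subset\R$ of full measure such that
\begin{equation}\label{3.6}
\|\mu_t-\mu_\tau\|\le|\lambda'|\big([\tau,t]\times\R^{d+m}\big)\qquad\text{for }\tau<t\text{ in }\mathcal T,
\end{equation}
where $\|\cdot\|$ is the total variation norm. Removing a null set, we may assume that $u(\tau,\cdot)\in\BV_\loc$ and $|\lambda'|(\{\tau\}\times\R^{d+m})=0$ for all $\tau\in\mathcal T$.

For $\tau\in\mathcal T$, fact (A4) covers almost all of the graph of $u(\tau,\cdot)$ by the graphs of countably many $C^1$ functions. Hence $\mu_\tau$ is carried by the labels of countably many sheets. Take all these sheets for $\tau$ in a countable dense subset of $\mathcal T$, and let $E$ be the set of their labels. For $t\in\mathcal T$, letting $\tau\uparrow t$ in \eqref{3.6} gives $\mu_t(E^c)=0$.

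Using countably many cutoffs $\chi$, we conclude that a countable union of sheets carries $\mu$. Its complement is an invariant Borel set, on which $\lambda$ vanishes by \eqref{3.3}.
\end{proof}

\subsection{Entering and leaving the graph}

Fix a sheet. The open set $O\cap\{\Delta\ne0\}$ is covered by countably many open boxes $Q=I\times Y$ such that $\overline Q\subset O$ and $\Phi$ is a diffeomorphism on a neighborhood of $\overline Q$. On such a box define
$$
w:=u\circ\Phi-p\in\BV(Q;\R^m),\qquad w_y:=w(\cdot,y).
$$

\begin{Lem}\label{L3}
For almost every $y\in Y$ and every $s_0\in I$ the following holds. If $w_y(s_0+)=0$, then $w_y$ vanishes on a right neighborhood of $s_0$. If $w_y(s_0-)=0$, then $w_y$ vanishes on a left neighborhood of $s_0$.

Consequently, for almost every $y$, the function $\mathbf 1_F(\cdot,y)$ is constant near every point of $I$ outside a discrete set, and $\Phi(s,y)\in J_u$ for every $s$ in that set.
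\end{Lem}

\begin{proof}
We divide the proof into two steps.

\smallskip\noindent
\textbf{1.} The function $\bar u:=p\circ\Phi^{-1}$ is $C^1$ on $\Phi(Q)$ and satisfies $\nabla\bar u\,A(z,\bar u)=G(z,\bar u)$. By \eqref{H1},
\begin{align*}
D(u-\bar u)\,A(z,\bar u)={}&D^du\,\big(A(z,\bar u)-A(z,\tilde u)\big)+\big(G(z,u)-G(z,\bar u)\big)\cL^{1+d}\\
&+(u^+-u^-)\big(A(z,\bar u)\cdot\nu\big)\,\cH^d\res J_u .
\end{align*}
Put $r:=|u^+-\bar u|+|u^--\bar u|$ on $J_u$ and $r:=2|\tilde u-\bar u|$ off $S_u$. The first two terms are bounded by $Cr\,(|D^du|+\cL^{1+d})$. On $J_u$ we have
$$
|u^+-u^-|\le r,\qquad|A(z,\bar u)\cdot\nu|\le|A(z,u^-)\cdot\nu|+Cr .
$$
Therefore
$$
\big|D(u-\bar u)\,A(z,\bar u)\big|\le Cr\,\Lambda,\qquad
\Lambda:=\cL^{1+d}+|Du|+|A(z,u^-)\cdot\nu|\,\cH^d\res J_u ,
$$
and $\Lambda(\Phi(Q))<\infty$ by \eqref{H2}.

Since $\partial_s\Phi=A(\Phi,p)$, the measure on the left is the image of $|\Delta|\,|D_sw|$ under $\Phi$. Hence $|D_sw|$ vanishes on $\{r\circ\Phi=0\}$, and $1/(r\circ\Phi)$ is integrable with respect to $|D_sw|$. By the slicing theorem (A3), for almost every $y$,
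\begin{equation}\label{3.7}
\int_I\frac{\dd|Dw_y|(s)}{|w_y(s+)|+|w_y(s-)|}<\infty ,
\end{equation}
and $|Dw_y|$ vanishes on the set where the denominator is zero.

\smallskip\noindent
\textbf{2.} Fix such a $y$, and suppose that $w_y(s_0+)=0$. Choose $\delta>0$ so that the integral in \eqref{3.7} over $I':=(s_0,s_0+\delta)$ is at most $1/4$. Let $M$ be the supremum of $|w_y(s\pm)|$ for $s\in I'$. Then
$$
M\le|Dw_y|(I')\le2M\cdot\tfrac14 ,
$$
so that $M=0$. The same argument applies on the left.

If instead a one-sided limit of $w_y$ is nonzero, then $w_y$ stays away from zero on that side. Now let $\Phi(s_0,y)\notin J_u$. By (A3), $w_y$ is continuous at $s_0$, and $(s_0,y)\in F$ exactly when $w_y(s_0)=0$. Thus $\mathbf 1_F(\cdot,y)$ is constant near $s_0$. At any other point it is constant on a left and on a right neighborhood. This gives the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{TG}}
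The proof is divided into four steps.

\smallskip\noindent
\textbf{1.} Fix a sheet $\Gamma$. By \eqref{3.5} and (A3), $\alpha_y:=\alpha(\cdot,y)$ is locally of bounded variation for almost every $y$, and $\lambda\res\Gamma=\int D\alpha_y\dd y$.

On the set $\{\Delta(\cdot,y)\ne0\}$, formula \eqref{3.4} and Lemma \ref{L3} show that
\begin{equation}\label{3.8}
D\alpha_y=\mathbf 1_F\,\partial_s|\Delta|\dd s+\big(\text{atoms at points $s$ with }\Phi(s,y)\in J_u\big).
\end{equation}
At the points of $\{\Delta(\cdot,y)=0\}$, the function $\alpha_y$ is continuous with value zero, because $0\le\alpha\le|\Delta|$. By (A1), $D\alpha_y$ gives no mass to this set.

\smallskip\noindent
\textbf{2.} Let $N\subset\Omega\setminus S_u$ be a Lebesgue-null Borel set which carries $D^cu$. The set $\Phi^{-1}(N)\cap\{\Delta\ne0\}$ is null, so Step 1 gives $|\lambda|(\Gamma\cap(N\times\R^m))=0$ for every sheet. By Lemma \ref{L2}, $\lambda$ vanishes on $N\times\R^m$. By \eqref{3.2}, the projection of $\lambda\res(N\times\R^m)$ onto $\Omega$ is $\dv^c_xV(\cdot,u)$. This proves (i).

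\smallskip\noindent
\textbf{3.} By Lemma \ref{L2} and \eqref{3.4}, almost every $z\in\Omega$ has the form $z=\Phi(t,y)$ for one of countably many sheets, where $(t,y)\in F$, $\Delta(t,y)\ne0$, and $y$ lies outside any prescribed null set. Approximate gradients of $u$ and of the local function $\bar u$ agree almost everywhere on $\{u=\bar u\}$. Hence we may assume that they agree at $z$, and then
$$
(x_z(s),p_z(s))=(x(s,y),p(s,y)),\qquad\Delta_z(s)=\Delta(s,y)/\Delta(t,y).
$$
By Lemma \ref{L3}, $\mathbf 1_F(\cdot,y)$ is locally constant at every $s$ with $(s,y)\in O$, $\Delta(s,y)\ne0$ and $\Phi(s,y)\notin J_u$. This proves (ii).

\smallskip\noindent
\textbf{4.} Under \eqref{Lax}, formula \eqref{3.2} shows that $\lambda\le0$ on $J_u\times\R^m$. Hence, for almost every $y$, the atoms in \eqref{3.8} are nonpositive. Suppose that $(t_-,y)\in O$ and $\Delta(t_-,y)\ne0$. Then $\Phi(t_-,y)\in J_u$ by (ii), and $w_y(t_-+)=0$. By (A3), $w_y(t_--)\ne0$. Thus $\alpha_y$ jumps from $0$ to $|\Delta(t_-,y)|>0$ at $t_-$, which is impossible. This proves (iii). \qed

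\section{Proofs of the Characteristic Formula and of the SBV-Like Regularity}

We modify $f$ outside the range of $u$ so that $f''$ is bounded, and take $m=1$, $V(p)=f'(p)$ and $G=0$.

\subsection{Proof of Theorem \ref{T2}}
By the chain rule, the diffuse part of \eqref{1.1} is \eqref{H1}. Its jump part is the Rankine--Hugoniot relation
\begin{equation}\label{4.1}
\nu\cdot\int_{u^-}^{u^+}A(v)\dd v=0 .
\end{equation}
Therefore $A(v)\cdot\nu=0$ for some $v$ between $u^-$ and $u^+$, and so $|A(u^\pm)\cdot\nu|\le C|u^+-u^-|$. Thus \eqref{H2} holds, and Theorem \ref{TG}(i) gives \eqref{2.2}.

Applying (A3) in each spatial direction, we obtain
$$
\dv_x^cf'(u)=\int\dv_x^cf'(u(t,\cdot))\dd t .
$$
This gives the statement for almost every $t$. \qed

\subsection{Proof of Theorem \ref{T1}}
The proof is divided into two steps.

\smallskip\noindent
\textbf{1.} At $\cH^d$-almost every jump point, the entropy inequalities and \eqref{4.1} give, for all $k$ between $u^-$ and $u^+$,
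$$
{\rm sgn}(u^+-u^-)\,\nu\cdot\int_k^{u^+}A(v)\dd v\le0,\qquad
{\rm sgn}(u^+-u^-)\,\nu\cdot\int_{u^-}^kA(v)\dd v\ge0 .
$$
Letting $k\to u^+$ in the first inequality and $k\to u^-$ in the second, we obtain \eqref{Lax}. The characteristics are straight lines, and
$$
\Delta_z(s)=\det\big({\rm Id}+(s-t)f''(u)\otimes\nabla_xu\big)=1+(s-t)q(t,x).
$$
We apply Theorem \ref{TG} in $\Omega=(0,\infty)\times\R^d$. Part (iii) gives $t_-=t_*$, and part (ii) describes $t_+$. This proves assertions (i) and (iii).

\smallskip\noindent
\textbf{2.} Suppose that $tq(t,x)<1$, and write $(t,x)=\Phi(t,y)$ as in Step 3 of the proof of Theorem \ref{TG}. Then $\Delta(0,y)\ne0$, and $\tilde u(\Phi(s,y))=\beta(y)$ for $0<s\le t$.

Near $(0,y)$ the map $\Phi$ is a diffeomorphism. There $u\circ\Phi$ is in BV up to $s=0$, and its trace is $\varphi(x(0,\cdot))$. The trace is also the limit along almost every line $y={\rm const}$. Hence $\beta(y)=\varphi(x(0,y))$ outside a null set of such $y$. This is \eqref{1.3}. \qed

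\section{Entropy Solutions with a Persistent Cantor Part}

By Theorem \ref{T2}, the level surfaces which carry a Cantor part must be tangent to $f''(u)$. Planes with this property and with different levels have different slopes, so they cross if they are close to each other. We avoid the crossings by bending the planes back periodically, on every scale. The bends create shocks, but a bend that involves a range of levels of length $h$ disturbs only a region of width $O(ht)$.

The datum is modeled on Alberti's construction of functions with a prescribed gradient on a large set \cite{A91}, and on Balogh's surfaces with large characteristic sets \cite{B}. The point here is that the structure survives the entropy evolution.

\begin{Pro}\label{P1}
Let $d\ge2$ and $f\in C^3$. Every open interval contains a value $v_0$ for which there are constants $R,C>0$ with the following property. For every $T>0$ and every sufficiently small $h>0$, there is a continuous function $\varphi:\R^d\to[v_0,v_0+h]$ such that
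\begin{itemize}
\item[(i)] $\varphi=v_0$ outside $B_{2R}(0)$, and $\|\varphi-v_0\|_{\BV}\le Ch$;
\item[(ii)] the entropy solution satisfies $|D^cu(t,\cdot)|\big(B_R(tf'(v_0))\big)>0$ for every $t\in[0,T]$.
\end{itemize}
\end{Pro}

We use the following form of the finite propagation speed \cite{K}. Suppose that two entropy solutions take values in an interval $I$ and agree initially on $\{a\le\xi\cdot x\le b\}$, where $a$ or $b$ may be infinite. Then they agree on
\begin{equation}\label{5.1}
\Big\{a+t\max_I\,\xi\cdot f'<\xi\cdot x<b+t\min_I\,\xi\cdot f'\Big\}.
\end{equation}
It is enough that they be entropy solutions in a neighborhood of this set. Indeed, the flux in Kru\v{z}kov's inequality for $|u-\bar u|$ equals $|u-\bar u|$ times a vector in the convex hull of $f'(I)$. One integrates that inequality over the intersection of \eqref{5.1} with a large backward cone.

\subsection{Proof of Proposition \ref{P1}}
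The proof is divided into six steps. Steps 1--5 concern solutions that depend only on $t$ and on $(x,y):=(x_1,x_2)$.

\smallskip\noindent
\textbf{1. Choice of the levels.}
Suppose first that $\xi_1f_1+\xi_2f_2$ is affine on a subinterval, for some $\xi\ne0$. On that range every function of $\xi_1x+\xi_2y$ evolves by translation. We take the datum $v_0+h\,\mathcal C(\xi_1x+\xi_2y)$, where $\mathcal C$ is the Cantor function, and pass to Step 6.

Otherwise there is a compact subinterval, with left endpoint $v_0$, on which $f_1''\ne0$ and the $C^1$ function $\kappa:=f_2''/f_1''$ has a nonzero derivative. Replacing $y$ by $-y$ if necessary, we may assume that on this subinterval
$$
0<c_0\le\kappa'\le C_0,\qquad|f_1''|\le L .
$$
Define the planes
$$
P_v(t,x):=\kappa(v)\big(x-f_1'(v)t\big)+f_2'(v)t .
$$
Since $f_2''=\kappa f_1''$, we have
\begin{gather}
\partial_vP_v(t,x)=\kappa'(v)\big(x-f_1'(v)t\big),\label{5.2}\\
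\big|(f_2'-\kappa(v)f_1')(w)-(f_2'-\kappa(v)f_1')(v)\big|\le C_0L\,|w-v|^2 .\label{5.3}
\end{gather}

Fix an integer $N\ge100\,C_0/c_0$. Let $h$ be so small that $I_0:=[v_0,v_0+h]$ lies in the subinterval and $h(1+LT)\le1/100$. For $k\ge0$ set
\begin{equation}\label{5.4}
\ell_k:=N^{-k},\qquad h_k:=hN^{-2k},\qquad\varepsilon_k:=h_k(1+LT)\le\tfrac1{100}N^{-k}\ell_k .
\end{equation}
Divide $I_0$ into $N^{2k}$ intervals of length $h_k$, called the intervals of \emph{generation} $k$. Each of them has $N^2$ \emph{children} of generation $k+1$. For $w\in[v_0,v_0+h)$, let $w_k$ be the largest point of $v_0+h_k\Z$ not exceeding $w$.

\smallskip\noindent
\textbf{2. The data.}
Let $\tau_k$ be the continuous $\ell_k$-periodic function which equals $x+\ell_k$ on $[0,\ell_k-h_k]$ and is affine on $[\ell_k-h_k,\ell_k]$. Then $\ell_k\le\tau_k\le2\ell_k$, and the variation of $\tau_k$ over a period is at most $2\ell_k$. For $I=[v,v+h_k]$ of generation $k$ and $w\in[v,v+h_k)$, define
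\begin{gather*}
Y_I(x,w):=\kappa(v)x+\sum_{j\ge k}\big(\kappa(w_{j+1})-\kappa(w_j)\big)\tau_j(x),\\
\varphi_I(x,y):=v+\cL^1\{w\in I:\,Y_I(x,w)<y\}.
\end{gather*}
Since $0\le\kappa(w_{j+1})-\kappa(w_j)\le C_0h_j$,
\begin{equation}\label{5.5}
0\le Y_I(x,w)-\kappa(v)x\le3C_0h_k\ell_k .
\end{equation}
Let $w<w'$, and let $i+1$ be the first generation that separates them. Then
$$
Y_I(x,w')-Y_I(x,w)\ge c_0h_{i+1}\ell_i-3C_0h_{i+1}\ell_{i+1}>0 .
$$
Thus $Y_I$ is strictly increasing in $w$. It is also continuous in $x$, so $\varphi_I$ is continuous and nondecreasing in $y$.

The variation of $Y_I(\cdot,w)$ on a unit interval is at most $|\kappa(v)|+2C_0\sum_jh_j$. Integrating in $w$, we see that $|D\varphi_I|$ has mass at most $Ch_k$ on every vertical strip of unit width.

Let $u_I$ be the entropy solution with datum $\varphi_I$. By comparison, it takes values in $I$ and is nondecreasing in $y$.

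\smallskip\noindent
\textbf{3. Confinement to a layer.}
We compare $u_I$ with the constant solutions $v$ and $v+h_k$, using \eqref{5.1} with $\xi=(-\kappa(v),1)$. By \eqref{5.3}--\eqref{5.5}, for $0\le t\le T$,
\begin{equation}\label{5.6}
u_I(t,x,y)=\begin{cases}
v&\text{if }y<P_v(t,x)-4C_0h_k\ell_k,\\
v+h_k&\text{if }y>P_v(t,x)+4C_0h_k\ell_k .
\end{cases}
\end{equation}

\smallskip\noindent
\textbf{4. Splitting of a layer.}
Fix $I=[v,v+h_k]$ and $n\in\Z$, and put $a:=(n-1)\ell_k$. On the cell
$$
n\ell_k\le x\le(n+1)\ell_k-h_k
$$
we have $\tau_k(x)=x-a$. For a child $I'=[v',v'+h_{k+1}]$, set $c_{I'}:=(\kappa(v')-\kappa(v))a$. Then $Y_I=Y_{I'}-c_{I'}$ for $x$ in the cell and $w\in[v',v'+h_{k+1})$. Hence the function
$$
U(t,x,y):=v+\sum_{I'}\big(u_{I'}(t,x,y+c_{I'})-v'\big)
$$
equals $\varphi_I$ over the cell at $t=0$.

By \eqref{5.6}, the term with index $I'$ is nonconstant only in the layer
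$$
|y-\Pi_{v'}(t,x)|\le4C_0h_{k+1}\ell_{k+1},\qquad\text{where }\ \Pi_w:=P_w-(\kappa(w)-\kappa(v))a .
$$
Consider the strip
$$
\Sigma:=\big\{0\le t\le T,\ \ (n-\tfrac14)\ell_k<x-f_1'(v)t<(n+\tfrac54)\ell_k\big\}.
$$
By \eqref{5.2} and \eqref{5.4}, on $\Sigma$ and for $w\in I$,
$$
\partial_w\Pi_w=\kappa'(w)\big(x-a-f_1'(w)t\big)\ge\tfrac12c_0\ell_k .
$$
The central planes of consecutive layers are therefore separated by at least
$$
\tfrac12c_0h_{k+1}\ell_k\ge50\,C_0h_{k+1}\ell_{k+1}.
$$
So over $\Sigma$ the layers are disjoint, and they are ordered like their levels.

It follows that, near each point over $\Sigma$, the function $U$ coincides with a vertical translate of one of the $u_{I'}$. Thus $U$ is an entropy solution there, with values in $I$. Applying \eqref{5.1} with $\xi=(1,0)$, we find that $u_I=U$ wherever
$$
n\ell_k+\varepsilon_k<x-f_1'(v)t<(n+1)\ell_k-\varepsilon_k .
$$

\smallskip\noindent
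\textbf{5. The Cantor part.}
Fix $t\in[0,T]$. By continuity in time with values in $L^1_\loc$, the countably many identities of Steps 3 and 4 hold at time $t$ on almost every vertical line. Fix such a line, with abscissa $x$. Call an interval $I=[v,v+h_k]$ of generation $k$ \emph{good} if
$$
{\rm dist}\big(x-f_1'(v)t,\ \ell_k\Z\big)>\varepsilon_k .
$$

Let $\sigma_I:=D_yu_I(t,x,\cdot)$. By Step 3, this is a nonnegative measure of mass $h_k$, supported in an interval of length $8C_0h_k\ell_k$. By Step 4, if $I$ is good, then $\sigma_I$ is a sum of translates of the measures $\sigma_{I'}$ of its children, with disjoint supports.

Start from $\sigma^0:=\sigma_{I_0}$. To pass from $\sigma^k$ to $\sigma^{k+1}$, discard the terms whose interval is not good, and split the others. We obtain a decreasing sequence of measures. Each $\sigma^k$ is a sum of at most $N^{2k}$ measures of mass $h_k$ with disjoint supports.

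The atoms of $\sigma^k$ have mass at most $h_k$, and its support has length at most $8C_0h\ell_k$. Hence the limit $\sigma^\infty\le\sigma_{I_0}$ is singular and has no atoms. It is therefore bounded by the Cantor part of $\sigma_{I_0}$. Its mass is $\cL^1(E_x)$, where $E_x$ is the set of levels $w$ such that $[w_k,w_k+h_k]$ is good for every $k$.

For fixed $w$ and $k$, the values of $x$ for which this interval is not good occupy a fraction $2\varepsilon_k/\ell_k$ of every unit interval. By Fubini's theorem and \eqref{5.4}, for every $x_0$,
$$
\int_{x_0}^{x_0+1}\cL^1(E_x)\dd x\ge h\Big(1-\sum_{k\ge0}\frac{2\varepsilon_k}{\ell_k}\Big)\ge\frac9{10}\,h .
$$
By (A3), the mass of $|D_y^cu_{I_0}(t,\cdot)|$ on $(x_0,x_0+1)\times\R$ is at least $9h/10$. Choose $x_0=f_1'(v_0)t$. By \eqref{5.6}, this mass lies within a distance of $t(f_1'(v_0),f_2'(v_0))$ that is bounded independently of $t$, $T$ and $h$.

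\smallskip\noindent
\textbf{6. Localization.}
In both cases of Step 1 we now have a continuous datum $\varphi^0$ with values in $I_0$. Regard it and its solution as functions on $\R^d$, independent of $x_3,\dots,x_d$. For a constant $R\ge1$, this solution has a Cantor part in $B_R(tf'(v_0))$ for all $t\in[0,T]$.

Let $\chi\in C_c^\infty(B_{2R})$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_{3R/2}$, and set $\varphi:=v_0+\chi(\varphi^0-v_0)$. Then (i) holds. On $I_0$ we have $|f'-f'(v_0)|\le Ch$. If $ChT<1/2$, finite propagation in the frame moving with velocity $f'(v_0)$ shows that the solutions with data $\varphi$ and $\varphi^0$ agree in $B_R(tf'(v_0))$ for $t\le T$. This gives (ii). \qed

\subsection{Proof of Theorem \ref{T3}}
For each $j\ge1$, let $\varphi_j$ be given by Proposition \ref{P1} with $T=j$ and $h\le\varepsilon'2^{-j}$, where $\varepsilon'\le1$. Let $K$ be a bound for $|f'|$ on $[v_0,v_0+1]$. Choose points $a_j\in\R^d$ with $|a_i-a_j|>4R+2K\max\{i,j\}$ for $i\ne j$, and set
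$$
\varphi:=v_0+\sum_{j\ge1}\big(\varphi_j(\cdot-a_j)-v_0\big).
$$
This function is continuous, and it has the required norm if $\varepsilon'$ is small. For $t\le j$, the domain of dependence of $B_R(a_j+tf'(v_0))$ meets the support of the $j$-th term only. Hence $u(t,\cdot)$ has a Cantor part in that ball. \qed

\subsection{Proof of Corollary \ref{C1}}
For $d\ge2$, Theorem \ref{T3} and (A3) give a solution with $D^c_xu\ne0$ in $(0,\infty)\times\R^d$.

Let $d=1$ and $Z:=\{f''=0\}$. Suppose that $\cL^1(Z)=0$. By (A1), $D^cu$ vanishes on $\tilde u^{-1}(Z)$, so that \eqref{2.2} gives $D^c_xu=0$. Then $D_t^cu=0$ by \eqref{H1}.

Suppose now that $\cL^1(Z\cap[a,b])>0$. If $Z$ contains an interval, a translating Cantor function is a solution that is not in SBV. Otherwise, for $0\le t<1$, the $C^1$ function
$$
Y_t(v):=\int_a^v|f''|+tf'(v)
$$
is strictly increasing on $[a,b]$. Set $u(t,x):=a+\int_a^b\mathbf 1_{\{x>Y_t(v)\}}\dd v$. Each indicator is transported with speed $f'(v)$, so $u$ satisfies all the entropy conditions with equality. The measure $D_xu(t,\cdot)$ is the image of $\cL^1\res[a,b]$ under $Y_t$. It has no atoms, and it gives positive mass to $Y_t(Z\cap[a,b])$. This set is null because $Y_t'=0$ on $Z$. Hence $u$ is not in SBV. \qed

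\section{Extension to Balance Laws and Hamilton--Jacobi Equations}

Theorem \ref{TG}(i) is local. The coefficients may therefore be cut off outside a compact set, and no growth conditions are needed.

\begin{The}\label{T4}
Let $\Omega\subset\R^{1+d}$ be open.
\begin{itemize}
\item[(i)] Let $f\in C^2$ and $g\in C^1$, and let $u\in L^\infty_\loc\cap\BV_\loc(\Omega)$ be a weak solution of
$$
u_t+\dv_x\big(f(t,x,u)\big)=g(t,x,u).
$$
Then $f_{uu}(t,x,\tilde u)\cdot D_x^cu=0$.
\item[(ii)] Let $H\in C^2$, and let $W$ be locally Lipschitz with $p:=\nabla_xW\in\BV_\loc(\Omega)$ and
$$
W_t+H(t,x,W,\nabla_xW)=0\qquad\text{almost everywhere}.
$$
Then $\sum_{i,j}H_{p_ip_j}(t,x,W,\tilde p)\,D_j^cp_i=0$. If the matrix $H_{pp}$ is definite at every point, then $\nabla_xW\in{\rm SBV}_\loc(\Omega)$.
\end{itemize}
\end{The}

\begin{proof}
We divide the proof into two steps accordingly.

\smallskip\noindent
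\textbf{1.} For (i), take $V=f_u$ and $G=g-\sum_k\partial_{x_k}f_k$. Conditions \eqref{H1}--\eqref{H2} follow as in \S4.1.

\smallskip\noindent
\textbf{2.} For (ii), take $u=(W,p)$, $V=H_p$ and $G=(p\cdot H_p-H,\,-H_x-H_Wp)$. The function $W_t=-H$ is in $\BV_\loc$. Condition \eqref{H1} follows from the chain rule, the identity $D_tp=D_xW_t$, and the symmetry of $D_xp$.

Write $[\,\cdot\,]$ for the jump across $J_u=J_p$. Since $(W_t,p)$ is a gradient, $([W_t],[p])=c\,\nu$ for a scalar $c$ with $|c|\ge|[p]|>0$. Hence
$$
c\,A(z,u^\pm)\cdot\nu=-[H]+H_p(z,W,p^\pm)\cdot[p]=O(|[p]|^2).
$$
Thus $|A(z,u^\pm)\cdot\nu|\le C|[p]|$, which gives \eqref{H2}. The first assertion now follows from Theorem \ref{TG}(i).

By Alberti's rank-one theorem \cite{A93}, the density of the Cantor part of the space-time Hessian of $W$, with respect to its total variation, has rank one. Being symmetric, it equals $\pm\,e\otimes e$ with $e=(e_t,e_x)$. The first assertion gives $H_{pp}e_x\cdot e_x=0$. If $H_{pp}$ is definite, then $e_x=0$, and so $D^cp=0$.
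\end{proof}

Taking $H=|p|^2-1$ and $W$ independent of $t$, we obtain the following consequence.

\begin{Cor}[Eikonal equation]
Let $W$ be a locally Lipschitz function on an open subset of $\R^d$, with $|\nabla W|=1$ almost everywhere. If $\nabla W\in\BV_\loc$, then $\nabla W\in{\rm SBV}_\loc$.
\end{Cor}

\begin{Rem}
For viscosity solutions and uniformly convex $H$, the SBV regularity in Theorem \ref{T4}(ii) is due to \cite{BDR,BT1}. For degenerate convex $H$, the absence of a Cantor part in the divergence of the velocity was proved in \cite{BT2}, under a BV assumption on the velocity and further hypotheses on the Lagrangian. Theorem \ref{T4} assumes that the gradient itself is in BV. It needs neither convexity nor the viscosity property.
\end{Rem}

\appendix
\section{Facts on Functions of Bounded Variation}

Facts (A1)--(A3) are in \cite[Chapter 3]{AFP}, and (A4) is in \cite[\S6.6]{EG}. Let $u\in\BV_\loc(\Omega;\R^m)$ with $\Omega\subset\R^n$.

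\begin{itemize}
\item[(A1)] The set $S_u\setminus J_u$ is $\cH^{n-1}$-null, and $D^du$ vanishes on $S_u$. If $m=1$ and $\cL^1(E)=0$, then $D^du$ vanishes on $\tilde u^{-1}(E)$.

\item[(A2)] If $u$ is bounded and $\eta\in C^1$, then $D^d\eta(u)=\nabla\eta(\tilde u)D^du$, and the jump part of $D\eta(u)$ is $(\eta(u^+)-\eta(u^-))\otimes\nu\,\cH^{n-1}\res J_u$. Composition with a $C^1$ diffeomorphism preserves the class $\BV_\loc$, approximate limits, jump points and traces. The derivative transforms by the usual change of variables.

\item[(A3)] Write points as $(s,y)\in\R\times\R^{n-1}$. If $\alpha\in L^1_\loc$ and $D_s\alpha$ is a Radon measure, then $\alpha_y=\alpha(\cdot,y)$ is in $\BV_\loc$ for almost every $y$, and
$$
D_s\alpha=\int D\alpha_y\dd y,\qquad|D_s\alpha|=\int|D\alpha_y|\dd y .
$$
For $u\in\BV_\loc$ the same identities hold for the Cantor parts. Moreover, for almost every $y$ and every $s$, one of two cases occurs. Either $(s,y)\notin S_u$ and $u_y(s-)=u_y(s+)=\tilde u(s,y)$, or $(s,y)\in J_u$ and $\{u_y(s-),u_y(s+)\}=\{u^-(s,y),u^+(s,y)\}$.

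\item[(A4)] A function in $\BV(\R^n)$ coincides with a $C^1$ function outside a set of arbitrarily small Lebesgue measure.
\end{itemize}

\end{document}
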